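\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amsfonts}

\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}

\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\app}{\mathrm{app}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The sharp time scale of spectral stability for the 2D Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The usual test for the stability of a steady ideal flow is the absence of unstable eigenvalues. We determine how much this test guarantees in two dimensions. For every smooth steady flow that passes it, solutions of the linearized equation grow at most like $e^{C\sqrt t}$, and perturbations of size $\epsilon$ stay small under the full Euler equation for a time of order $\log^2(1/\epsilon)$. Both statements are optimal. We construct a smooth monotone shear flow with purely imaginary spectrum for which the linear growth is attained, and for which smooth perturbations of size $\epsilon$ reach a fixed size in the energy norm within a time of order $\log^2(1/\epsilon)$.
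\end{abstract}

\maketitle

\section{Introduction}
In two dimensions the velocity $\bu$ of an ideal incompressible fluid transports its own vorticity $\omega=\curl\bu$, so that
\begin{align}
	\frac{\partial\omega}{\partial t}+\bu\cdot\nabla\omega=0. \label{eqn:Euler}
\end{align}
Linearizing at a steady flow $\bu_0$, with vorticity $\omega_0$, leads to the operator
\begin{align*}
	L=L_0+K,\qquad L_0=-\bu_0\cdot\nabla,\qquad K=-\nabla\omega_0\cdot\curl^{-1}.
\end{align*}
In $L^2$ the operator $L_0$ is skew-adjoint and $K$ is compact. The essential spectrum is therefore imaginary. It was found in \cite{SL03} for flows with arbitrarily long trajectories, and by Cox \cite{C14} in general, in terms of the periods of the streamlines. The rest of the spectrum consists of eigenvalues. We call $\bu_0$ \emph{spectrally stable} if none of them has positive real part.

An unstable eigenvalue is known to produce nonlinear instability \cite{BGS02,G00,L04,VF03}, with perturbations of size $\epsilon$ escaping in a time of order $\log(1/\epsilon)$. Much less is known about spectrally stable flows. Compactness of $K$ gives only $\|e^{tL}\|=e^{o(t)}$, and the better results available use additional structure. Arnold's theorem \cite{A65} requires a definite conserved quadratic form. Lin and Zeng \cite{LZ22} prove polynomial bounds when this form has finite Morse index. For monotone shear flows without embedded eigenvalues there is inviscid damping, both linear \cite{WZZ18} and, under further hypotheses, nonlinear \cite{BM15,IJ23,MZ24}. The effect of an embedded eigenvalue on the linearized equation is studied in \cite{RZ24}, and \cite{LRWZ26} shows that such eigenvalues cause growth, which is stronger when they are multiple.

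In this paper we find the worst possible behavior of a spectrally stable flow, for both the linear and the nonlinear equation. No assumption is made on the streamlines, on the stagnation points, or on the relation between vorticity and stream function. The domain $\Omega$ may be
\begin{enumerate}
	\item a smooth, bounded, connected domain in $\mathbb{R}^2$;
	\item a periodic channel;
	\item a flat torus.
\end{enumerate}
Velocity fields are always tangent to $\partial\Omega$, and $\|\cdot\|$ denotes the $L^2$ norm or the corresponding operator norm. Precise definitions are given in Section \ref{sec:def}.

\begin{theorem} \label{thm:upper}
Let $\bu_0\in C^4(\bar\Omega)$ be a steady flow, and let $\Lambda$ be the supremum of $\re\lambda$ over the spectrum of $L$. There is a constant $C$, depending only on $\Omega$ and an upper bound for $\|\bu_0\|_{C^4}$, with the following properties.
\begin{enumerate}
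	\item[(a)] For all $t\geq0$ we have $\|e^{tL}\|\leq Ce^{\Lambda t+C\sqrt t}$.
	\item[(b)] If $\Lambda=0$ and $\epsilon\leq C^{-1}$, then every perturbed solution of (\ref{eqn:Euler}) with $\|\omega(0)-\omega_0\|\leq\epsilon$ satisfies
	\begin{align*}
		\|\omega(t)-\omega_0\|\leq\min\big\{C\epsilon e^{C\sqrt t},\sqrt\epsilon\big\}\qquad\text{for }0\leq t\leq C^{-1}\log^2(1/\epsilon).
	\end{align*}
\end{enumerate}
\end{theorem}

One might expect the true growth to be polynomial, as it is in finite dimensions. Our second result shows that neither part of Theorem \ref{thm:upper} can be improved. This is so even if the perturbation is small in a high Sobolev norm and its growth is measured only in the energy norm.

\begin{theorem} \label{thm:lower}
There is a strictly increasing $C^\infty$ shear flow $\bu_0=(U(y),0)$ in a periodic channel, as close as desired to Couette flow in $C^1$, such that the spectrum of $L$ is purely imaginary and the following hold for some $C,\delta_0>0$.
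\begin{enumerate}
	\item[(a)] There is a smooth $w$ with $\|\curl^{-1}e^{tL}w\|\geq e^{\sqrt t/C}$ for all large $t$.
	\item[(b)] For every $m$, and every sufficiently small $\epsilon>0$, there is a smooth perturbed solution of (\ref{eqn:Euler}) such that $\|\omega(0)-\omega_0\|_{H^m}\leq\epsilon$ and
	\begin{align*}
		\|\bu(t)-\bu_0\|\geq\delta_0\qquad\text{for some }0<t\leq C\log^2(1/\epsilon).
	\end{align*}
\end{enumerate}
\end{theorem}

Thus there is a gap in the possible escape times. A smooth steady flow either has an unstable eigenvalue, and breaks down on the time scale $\log(1/\epsilon)$, or it survives on the scale $\log^2(1/\epsilon)$, and the second scale does occur. Since $\|e^{tL}\|\geq e^{\Lambda t}$, the uniformity of the constant in Theorem \ref{thm:upper} also gives a finite-time criterion for the existence of an unstable eigenvalue.

\begin{cor}
A steady flow in $C^4(\bar\Omega)$ has an unstable eigenvalue if and only if $\|e^{tL}\|>Ce^{C\sqrt t}$ for at least one $t>0$. Moreover, $t^{-1}\log\|e^{tL}\|=\Lambda+O(t^{-1/2})$ as $t\to\infty$, uniformly over steady flows that are bounded in $C^4$.
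\end{cor}

The upper bound rests on two observations. The symmetric part of $K$ is one order smoother than $K$ itself, and a particle spends little time near any point at which the fluid is moving. Together these give a Hilbert--Schmidt estimate, to which we apply the classical method of characteristic functions \cite{NF70} and the Gearhart--Pr\"uss argument \cite{P84,HS10}. The passage to the nonlinear equation uses the weak separation of typical trajectories, an idea due to Lin \cite{L04}.

For the example we solve an inverse problem for the Rayleigh equation, so that its Wronskian contains a singular inner factor. Zeros of infinite order on the continuous spectrum go back to Pavlov's work on Schr\"odinger operators \cite{P68}, and the thin-layer scaling that we use appears in \cite{BCY97,LZ11}. The nonlinear instability is proved with an approximate solution of high order, as in \cite{G00}, but there is no unstable mode from which to start. We use instead an infinite sequence of approximate modes with growth rates $3^{-n}\sigma_0$, each generated by the cubic self-interaction of the next.


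\section{Definitions and notation}
\label{sec:def}
Let $X_0$ be the space of zero mean functions in $L^2(\Omega)$. For $w\in X_0$, we let $\curl^{-1}w$ be the divergence-free tangent field whose curl is $w$ and whose circulation around each boundary component is zero. (On the torus we ask instead that it have zero mean.) This operator is bounded from $X_0$ to $H^1$, and has an integral kernel bounded by $C/|x-x'|$.

Let $\Phi_t$ be the flow of $\bu_0$. We define $L_0$ to be the generator of the unitary group $e^{tL_0}w=w\circ\Phi_{-t}$ on $X_0$. The operator $K$ is bounded from $X_0$ to $X_0\cap H^1$, hence compact on $X_0$. It follows that $\Lambda\geq0$, and that every point of the spectrum of $L$ off the imaginary axis is an eigenvalue.

A \emph{perturbed solution} is a solution of (\ref{eqn:Euler}) with bounded vorticity such that $\bu(0)=\bu_0+\curl^{-1}w(0)$ for some real $w(0)\in X_0$. Such solutions exist globally and are unique, and they are smooth if the data are. The circulations (on the torus, the mean velocity) are conserved. Therefore $w=\omega-\omega_0$ satisfies
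\begin{align}
	\partial_tw+\bu\cdot\nabla w=Kw,\qquad \bu=\bu_0+\curl^{-1}w. \label{eqn:pert}
\end{align}

The letter $C$ denotes a constant that may change from line to line. In Section \ref{sec:stream} it depends only on $\Omega$ and an upper bound for $\|\bu_0\|_{C^4}$. The Hilbert--Schmidt norm is written $\|\cdot\|_{HS}$. We will use the numbers
\begin{align*}
	\kappa_k=2k\coth k.
\end{align*}
Note that $1/\kappa_k$ is the value at $(0,0)$ of the Dirichlet Green function of $k^2-\partial_y^2$ on $[-1,1]$.


\section{Analytic preliminaries}
We begin with an abstract growth bound.

\begin{prop} \label{prop:abstract}
Let $L=L_0+K$ on a Hilbert space, with $L_0$ skew-adjoint and $K$ bounded. Suppose that there is a compact operator $B$ such that
\begin{align}
	\re\langle Kw,w\rangle\leq\|Bw\|^2\ \text{ for all }w,\qquad M:=\sup_{\tau\in\mathbb{R}}\big\|B(1+i\tau-L_0)^{-1}\big\|_{HS}<\infty. \label{hyp}
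\end{align}
If the spectrum of $L$ lies in $\{\re z\leq\Lambda\}$, where $0\leq\Lambda\leq\|K\|$, then $\|e^{tL}\|\leq Ce^{\Lambda t+C\sqrt t}$ for $t\geq0$. The constant depends only on upper bounds for $\|K\|$, $\|B\|$ and $M$.
\end{prop}

This follows from a resolvent estimate.

\begin{lemma} \label{lem:res}
If $0<\eta\leq1$ and $\re z\geq\Lambda+2\eta$, then $\|(z-L)^{-1}\|\leq Ce^{C/\eta}$.
\end{lemma}

\begin{proof}
Put $m=1+\|K\|+2\|B\|^2$. We may assume that $\re z\leq4m$. Choose an orthogonal projection $\Pi$ of finite rank with $\|(I-\Pi)B\|^2\leq\eta$, and set $D=\Pi B$ and $A=L-2D^*D$. Then $\|A-L_0\|\leq m$ and
\begin{align*}
	\re\langle Aw,w\rangle\leq\eta\|w\|^2-\|Dw\|^2.
\end{align*}
Hence $R(z)=(z-A)^{-1}$ exists for $\re z>\eta$, with norm at most $(\re z-\eta)^{-1}$. On the range of $\Pi$ define
\begin{align*}
	\Theta(z)=I-2DR(z)D^*.
\end{align*}
If $w=R(z)D^*f$, then $\|f\|^2-\|\Theta f\|^2=4\re\langle(z-A)w,w\rangle-4\|Dw\|^2$, and so
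\begin{align}
	0\leq\|f\|^2-\|\Theta(z)f\|^2\leq4(\re z+m)\|R(z)D^*f\|^2. \label{eqn:defect}
\end{align}
In particular, $\Theta(z)$ is a contraction.

Suppose that $\re z=4m$. A Neumann series and the normality of $L_0$ give
\begin{align*}
	\|R(z)D^*\|_{HS}\leq2\|(z-L_0)^{-1}B^*\|_{HS}\leq2M,\qquad\|I-\Theta(z)\|\leq\tfrac12.
\end{align*}
The singular values of $\Theta(z)$ thus lie in $[\frac12,1]$, where $-\log s\leq1-s^2$. From (\ref{eqn:defect}) we obtain
\begin{align*}
	h(z):=-\log|\det\Theta(z)|\leq\tr(I-\Theta^*\Theta)\leq80mM^2\qquad\text{if }\re z=4m.
\end{align*}
This bound does not depend on the rank of $\Pi$.

Now let $\re z>\Lambda+\eta$. If $\Theta(z)f=0$, then $w=R(z)D^*f$ satisfies $f=2Dw$ and $(z-L)w=0$, so $f=0$. Hence $h$ is a nonnegative harmonic function in this half-plane. By Harnack's inequality, $h(z)\leq C/\eta$ for $\Lambda+2\eta\leq\re z\leq4m$. A contraction satisfies $\|\Theta^{-1}\|\leq|\det\Theta|^{-1}$, so the result follows from the identity
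\begin{align*}
	(z-L)^{-1}=R+2RD^*\Theta^{-1}DR.
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:abstract}]
Since $\|e^{tL}\|\leq e^{mt}$, Plancherel's theorem bounds the $L^2$ norm of $(z-L)^{-1}w$ on every line $\re z=x\geq4m$ by $C\|w\|$. By the resolvent identity and Lemma \ref{lem:res}, the same holds for every $x\geq\Lambda+2\eta$ with the bound $Ce^{C/\eta}\|w\|$. The Paley--Wiener theorem gives
\begin{align*}
	\int_0^\infty e^{-2(\Lambda+2\eta)s}\|e^{sL}w\|^2ds\leq Ce^{C/\eta}\|w\|^2.
\end{align*}
For $t\geq1$ and $t-1\leq s\leq t$ we have $\|e^{tL}w\|\leq e^m\|e^{sL}w\|$. Therefore $\|e^{tL}\|\leq Ce^{C/\eta}e^{(\Lambda+2\eta)t}$, and we take $\eta=t^{-1/2}$.
\end{proof}


\section{The streamline estimates}
\label{sec:stream}
In this section we verify (\ref{hyp}) for the Euler operator, and then compare the streamlines of $\bu_0$ with the trajectories of a nearby flow.

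\begin{prop} \label{prop:B}
The compact operator $B=|\nabla^2\omega_0|^{1/2}\curl^{-1}$ satisfies (\ref{hyp}), with $M\leq C$.
\end{prop}

The proposition is contained in Lemmas \ref{lem:sym} and \ref{lem:HS}.

\begin{lemma} \label{lem:sym}
We have $\re\langle Kw,w\rangle\leq\|Bw\|^2$ for all $w\in X_0$.
\end{lemma}

\begin{proof}
We first check that $\bY=\nabla^\bot\omega_0$ is tangent to $\partial\Omega$. Otherwise the tangential derivative $\partial_s\omega_0$ is nonzero on some boundary arc. Since $\bu_0\cdot\nabla\omega_0=0$, the velocity vanishes on this arc. Its normal derivative there is then $\pm\omega_0$ times the unit tangent. Differentiating $\bu_0\cdot\nabla\omega_0=0$ in the normal direction gives $\omega_0\partial_s\omega_0=0$ on the arc, which is a contradiction.

We may assume that $w$ is real. The field $\bv=\curl^{-1}w$ satisfies $w\bv^\bot=\bv\cdot\nabla\bv-\frac12\nabla|\bv|^2$. Both $\bv$ and $\bY$ are tangent and divergence free, so
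\begin{align*}
	\langle Kw,w\rangle=-\int_\Omega w\bv^\bot\cdot\bY=\int_\Omega(\bv\cdot\nabla\bY)\cdot\bv\leq\int_\Omega|\nabla^2\omega_0||\bv|^2.
\end{align*}
\end{proof}

Stagnation points will be handled by the following inequality, valid for real $f\in C^2(\bar\Omega)$ and $\delta>0$:
\begin{align}
	\int_{\{|f|<\delta\}}|\nabla f|^2\leq C\delta\|f\|_{C^2}. \label{eqn:sub}
\end{align}
To prove it, write the left side as $\int\nabla f_\delta\cdot\nabla f$, where $f_\delta$ is the truncation of $f$ at $\pm\delta$, and integrate by parts.

\begin{lemma} \label{lem:HS}
We have $\|B(1+i\tau-L_0)^{-1}\|_{HS}\leq C$ for all $\tau\in\mathbb{R}$.
\end{lemma}

\begin{proof}
The operator has a kernel bounded by $C|\nabla^2\omega_0(x)|^{1/2}F_x(x')$, where
\begin{align*}
	F_x(x')=\int_0^\infty\frac{e^{-t}\,dt}{|x-\Phi_tx'|}.
\end{align*}
Fix $x$ with $\bu_0(x)\neq0$. Let $r_0=|\bu_0(x)|/C$ be so small that $|\bu_0-\bu_0(x)|\leq\frac12|\bu_0(x)|$ on the disc $D(x,r_0)$, and let $r\leq r_0/2$. During one passage through $D(x,r_0)$, a trajectory moves monotonically in the direction of $\bu_0(x)$, so it spends time at most $Cr/r_0$ in $D(x,r)$. A complete passage that meets $D(x,r_0/2)$ takes time at least $C^{-1}$. Therefore the function
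\begin{align*}
	N_r(x')=\int_0^\infty e^{-t}\mathbf{1}_{D(x,r)}(\Phi_tx')\,dt
\end{align*}
is bounded by $Cr/r_0$. Its integral is at most $\pi r^2$, so $r^{-1}\|N_r\|\leq C(r/r_0)^{1/2}$. We sum this over dyadic $r$, and apply Minkowski's inequality to the part of the kernel at distance more than $r_0/2$ from $x$. The result is
\begin{align*}
	\|F_x\|^2\leq C\big(1+\log_+(1/|\bu_0(x)|)\big).
\end{align*}

It remains to bound $\int|\nabla^2\omega_0|\log_+(1/|\bu_0|)$. By (\ref{eqn:sub}), the set on which $|f|<\delta$ and $|\nabla f|\geq\delta^{1/3}$ has measure at most $C\delta^{1/3}\|f\|_{C^2}$. Apply this in turn to the components of $\bu_0$, $\nabla\bu_0$ and $\nabla^2\bu_0$, at the levels $\delta$, $\delta^{1/3}$ and $\delta^{1/9}$. We find that $|\nabla^3\bu_0|\leq C\delta^{1/27}$ on $\{|\bu_0|<\delta\}$, except on a set of measure $C\delta^{1/27}$. Hence
\begin{align*}
	\int_{\{|\bu_0|<\delta\}}|\nabla^2\omega_0|\leq C\delta^{1/27}\qquad(0<\delta<1),
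\end{align*}
and integrating against $d\delta/\delta$ completes the proof.
\end{proof}

Next let $\bu$ be the velocity of a perturbed solution. Let $\widetilde\Phi_{t,s}x$ be the position at time $s\leq t$ of the particle that $\bu$ brings to $x$ at time $t$. Trajectories near a hyperbolic point separate exponentially, but the next lemma shows that this does not affect the comparison in $L^2$.

\begin{lemma} \label{lem:flow}
If $\|\bu-\bu_0\|\leq\mu$ on $[s,t]$, then
\begin{align*}
	\big\|f\circ\widetilde\Phi_{t,s}-f\circ\Phi_{s-t}\big\|\leq C(1+t-s)\mu^{1/24}\|f\|_{H^1}.
\end{align*}
\end{lemma}

\begin{proof}
Put $T=1+t-s$ and $\delta=\mu^{1/6}$. We may assume that $T^3\delta$ is as small as we need, since otherwise the estimate is trivial. After reversing time, we must compare two forward flows on an interval of length at most $T$.

Suppose that a trajectory of $\bu_0$ meets the set $\{|\bu_0|<\delta,\ |\nabla\bu_0|>1/T\}$. It then stays for a unit time in $\{|\bu_0|<C\delta,\ |\nabla\bu_0|>1/(2T)\}$, which by (\ref{eqn:sub}) has measure at most $CT^2\delta$. Since area is preserved, the initial points for which this happens before time $T$ have measure at most $CT^3\delta$.

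We claim that along any other trajectory the linearized flow, between any two times in $[0,T]$, has norm at most $H=CT\delta^{-2}$. If the speed is less than $\delta$ at some time, then $|\nabla\bu_0|\leq1/T$ at that time. A continuity argument shows that $|\bu_0|\leq e^2\delta$ and $|\nabla\bu_0|\leq2/T$ on the whole interval, so the linearized flow is bounded. Suppose instead that the speed is always at least $\delta$, and write a solution of the variational equation as $p\,\bu_0+q\,\bu_0^\bot/|\bu_0|^2$. The vector $\bu_0$ is itself a solution and area is preserved, so $q$ is constant and $|\dot p|\leq C|q|\delta^{-2}$. This proves the claim.

By Chebyshev's inequality, the integral of $|\bu-\bu_0|$ along the perturbed trajectory is at most $\delta^5$, except for initial points in a set of measure $CT\delta$. For a point outside both exceptional sets, let $d$ be the largest distance between the two trajectories up to a given time. Duhamel's formula gives $d\leq H(\delta^5+CTd^2)$. Since $H^2T\delta^5=CT^3\delta$ is small, continuity gives $d\leq2H\delta^5$.

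Thus the two flow maps differ by at most $r=CT^3\delta$ outside a set of measure $r$. Extend $f$ across the boundary, and let $\tilde f$ be its mollification at scale $r^{1/2}$. Then $\|f-\tilde f\|$ and $r\|\nabla\tilde f\|_{L^\infty}$ are at most $Cr^{1/2}\|f\|_{H^1}$. The exceptional set contributes at most $Cr^{1/4}\|\tilde f\|_{L^4}$. The total is at most $Cr^{1/4}\|f\|_{H^1}$, as required.
\end{proof}

\begin{lemma} \label{lem:duhamel}
Suppose that $z(t)\in X_0$ solves $\partial_tz+\bu\cdot\nabla z=Kz+f$ for $t\geq t_1$. Put $\mu(t)=\sup_{[t_1,t]}\|\bu-\bu_0\|$ and
\begin{align*}
	I(t)=\|z(t_1)\|+\int_{t_1}^t\|f(s)\|\,ds+\mu(t)^{1/24}\int_{t_1}^t(1+t-s)\|z(s)\|\,ds.
\end{align*}
Then
\begin{align*}
	\|z(t)\|\leq CI(t)+C\int_{t_1}^t\|e^{(t-s)L}\|\,I(s)\,ds.
\end{align*}
\end{lemma}

\begin{proof}
Integrate along the trajectories of $\bu$, and apply Lemma \ref{lem:flow} to $Kz(s)\in H^1$. This gives
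\begin{align*}
	z(t)=F(t)+\int_{t_1}^te^{(t-s)L_0}Kz(s)\,ds,\qquad\|F(t)\|\leq CI(t).
\end{align*}
The solution of this Volterra equation is $z(t)=F(t)+\int_{t_1}^te^{(t-s)L}KF(s)\,ds$.
\end{proof}


\section{The extremal shear flow}
\label{sec:shear}
We now work in the channel $x\in\mathbb{R}/2\pi\mathbb{Z}$, $|y|\leq h$, with $\bu_0=(U(y),0)$. Writing $w=\Delta\psi$ and $\curl^{-1}w=(-\psi_y,\psi_x)$, equation (\ref{eqn:pert}) becomes
\begin{align}
	w_t+Uw_x-U''\psi_x+\psi_xw_y-\psi_yw_x=0. \label{eqn:channel}
\end{align}
Let $\varphi(y,c)$ solve the Rayleigh equation
\begin{align}
	\varphi''-\varphi=\frac{U''}{U-c}\,\varphi \label{eqn:Ray}
\end{align}
with $\varphi(-h,c)=0$ and $\varphi'(-h,c)=1$, and define the Wronskian $W(c)=\varphi(h,c)$. For nonreal $c$, the number $-ic$ is an eigenvalue of $L$ on the harmonic $e^{ix}$ exactly when $W(c)=0$.

We will choose $W$ first, and then find $U$. For a small $a>0$ and $\im\zeta\geq0$, let
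\begin{align*}
	p(\zeta)=(ia/\zeta)^{1/2},\qquad E(\zeta)=e^{-p(\zeta)^2-2p(\zeta)},
\end{align*}
where $|\arg p|\leq\pi/4$. Here $e^{-p^2}$ is a singular inner function, and the factor $e^{-2p}$ makes $E$ smooth in the closed half-plane, with a zero of infinite order at the origin. Let $J=\{\xi\in\mathbb{R}:\frac12\leq|\xi|\leq\frac32\}$.

\begin{lemma} \label{lem:model}
If $a$ is small, there is an odd, real, smooth function $g$, supported in $J$, such that
\begin{align*}
	W_0(\zeta):=1+\frac1\pi\int\frac{g(\xi)}{\xi-\zeta}\,d\xi=E(\zeta-1)E(\zeta+1)e^{q(\zeta)}\qquad(\im\zeta>0),
\end{align*}
where $q$ is bounded and smooth in the closed half-plane. Moreover, $\re W_0\geq-\frac25$ and $W_0(0)>0$. Both $W_0$ and $g$ vanish to infinite order at $\pm1$.
\end{lemma}

\begin{proof}
Let $F(\zeta)=-\sum_\pm(p^2+2p)(\zeta\pm1)$. Its imaginary part $\theta$ on the real axis is odd. Choose an even cutoff $\chi$, supported in $J$ and equal to one near $\pm1$, and put
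\begin{align*}
	q(\zeta)=-\frac1\pi\int\frac{(1-\chi)\theta}{\xi-\zeta}\,d\xi.
\end{align*}
The numerator is smooth, and its $j$th derivative is $O(a^{1/2}(1+|\xi|)^{-1/2-j})$. Hence $q$ is smooth up to the axis, is $O(a^{1/2})$, and tends to zero at infinity. On the axis $\im(F+q)=\chi\theta$. Thus $e^{F+q}$ is positive on $\mathbb{R}\setminus J$, and extends by reflection to a function that is holomorphic off $J$ and equals one at infinity. Cauchy's formula gives the stated representation, with $g=\im e^{F+q}$.

We have $|E|\leq1$. If $|E|>1/e$, then $|\im p|\leq\re p<\frac12$, so $|\im(p^2+2p)|<\frac32$ and $\re E>0$. Hence $\re E\geq-1/e$ everywhere. At each point one of the factors $E(\zeta\pm1)$ is $1+O(a^{1/2})$, and the lower bound for $\re W_0$ follows.
\end{proof}

We fix $a$ for the rest of the paper.

\begin{prop} \label{prop:inverse}
For every small $\gamma>0$ there is an odd, smooth, strictly increasing profile $U:[-h,h]\to[-1,1]$, with $U(\pm h)=\pm1$, such that
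\begin{align*}
	W(c)=\sinh(2h)\,W_0(c/\gamma).
\end{align*}
In the variable $\xi=U/\gamma$ we have $U''=P_\gamma(\xi)=\pi^{-1}g(\xi)q_\gamma(\xi)$. As $\gamma\to0$, we have $h\to1$ and $U'\to1$ uniformly, while as functions of $\xi$ we have $U'\to1$ and $q_\gamma\to\kappa_1$ in $C^\infty([-2,2])$.
\end{prop}

\begin{proof}
We seek $U$ in the form $y=\int_0^U\rho$, where $\rho$ is even and positive on $[-1,1]$, with $\rho(\pm1)=1$. Then $h=\int_0^1\rho$ and $U''=-\rho'/\rho^3$.

We first recall the formula for $W$ in terms of the regular solution (\textit{cf.} \cite{WZZ18}). For $|\re c|\leq\frac12$, let $\varphi_1$ solve
\begin{align}
	\varphi_1(u,c)=1+\int_{\re c}^u\frac{\rho(s)}{(s-c)^2}\int_{\re c}^s\rho(r)(r-c)^2\varphi_1(r,c)\,dr\,ds. \label{eqn:Volterra}
\end{align}
Since $|r-c|\leq|s-c|$, the Neumann series converges. Its sum is continuous in $(u,c)$ and depends continuously on $\rho\in C^0$. It satisfies $\varphi_1=1+O(|u-\re c|^2)$, with $\varphi_1\geq1$ for real $c$. Suppose that $\rho$ is smooth. Then $(U-c)\varphi_1(U,c)$ solves (\ref{eqn:Ray}), and for small $\im c>0$ reduction of order gives
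\begin{align*}
	W(c)=-\cN(c)\int_{-1}^1\frac{\rho\,du}{(u-c)^2\varphi_1^2},\qquad\cN(c)=(1-c^2)\varphi_1(-1,c)\varphi_1(1,c).
\end{align*}
The integral equals
\begin{align*}
	\int_{-1}^1\frac{\rho\,(\varphi_1^{-2}-1)}{(u-c)^2}\,du-\frac{2}{1-c^2}+\int_{-1}^1\frac{\rho'(u)}{u-c}\,du.
\end{align*}
The first integrand is bounded, and is real when $c$ is real. Hence $W$ is continuous up to $(-\frac12,\frac12)$, and $\im W(c+i0)=-\pi\cN(c)\rho'(c)$.

We therefore solve
\begin{align}
	\rho(u)=1-\frac{\sinh2h}{\pi}\int_{-1}^u\frac{g(s/\gamma)}{\cN(s)}\,ds, \label{eqn:fixed}
\end{align}
where $h$ and $\cN$ depend on $\rho$. Consider the even continuous functions with $|\rho-1|\leq\frac12$. For these, $\cN$ is even and at least $\frac34$ on $[-\frac12,\frac12]$. The right side of (\ref{eqn:fixed}) is then even, uniformly Lipschitz, and within $C\gamma$ of one. Schauder's theorem gives a solution.

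For the regularity, use the algebra norms $|f|_n=\sum_{j\leq n}\gamma^j\|f^{(j)}\|_{L^\infty}/j!$. For real $c$, the substitution $u=c+\theta(\pm1-c)$ turns (\ref{eqn:Volterra}) into a Volterra equation on $0\leq\theta\leq1$, with kernel
\begin{align*}
	(\pm1-c)^2\,\rho\big(c+\theta_1(\pm1-c)\big)\,\rho\big(c+\theta_2(\pm1-c)\big)\,(\theta_2/\theta_1)^2,\qquad0\leq\theta_2\leq\theta_1\leq\theta.
\end{align*}
When $\rho=1$ we have $\cN=\cN_1:=\sinh(1-c)\sinh(1+c)$. Summing the Neumann series in the norm $|\cdot|_n$ with respect to $c$, we see that $|\rho-1|_n=O(\gamma)$ implies $|\cN-\cN_1|_n=O(\gamma)$. Then (\ref{eqn:fixed}) gives $|\rho-1|_{n+1}=O(\gamma)$. By induction $\rho$ is smooth, and the stated limits hold with
\begin{align*}
	q_\gamma(\xi)=\frac{\sinh2h}{\cN(\gamma\xi)\rho(\gamma\xi)^3}\longrightarrow\frac{\sinh2}{\sinh^21}=\kappa_1.
\end{align*}

Finally, $U''=0$ unless $U\in\gamma J$. Hence $W$ is holomorphic off $\gamma J$, real on $\mathbb{R}\setminus\gamma J$, and equal to $\sinh2h$ at infinity. The difference $W(c)-\sinh(2h)W_0(c/\gamma)$ has real boundary values on $\gamma J$. It therefore extends to an entire function, which vanishes at infinity.
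\end{proof}

Put $\alpha=a\gamma$. By Lemma \ref{lem:model}, $W$ is bounded and has no zeros in the upper half-plane, and $W(c)e^{i\alpha/(c-\gamma)}$ is bounded there. For bounded $\sigma=\im c>0$ we have
\begin{align}
	|W(c)|\geq e^{-\alpha/\sigma-C/\sqrt\sigma},\qquad|W(\gamma+i\sigma)|=e^{-\alpha/\sigma+O(1/\sqrt\sigma)}. \label{eqn:Wbound}
\end{align}
Also $W$ is bounded away from zero near $\pm3\gamma$.

We say that a function or operator is \emph{polynomially bounded} if, for each $m$, its norm in $H^m$ is $O(\sigma^{-N})$ for some $N$. Let $\varphi^+$ be the solution of (\ref{eqn:Ray}) with $\varphi^+(h)=0$ and $(\varphi^+)'(h)=-1$. Fix a smooth function $\vartheta(y)$ that vanishes for $y\leq h/2$ and has $\vartheta(h)=1$. We define
\begin{align*}
	\tilde\varphi(y,c)=\varphi(y,c)-W(c)\vartheta(y),\qquad\ell_c(S)=\int_{-h}^h\frac{\varphi^+(y,c)S(y)}{i(U-c)}\,dy.
\end{align*}

\begin{lemma} \label{lem:stable}
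If $\gamma$ is small, the spectrum of $L$ is purely imaginary. Let $\lambda$ be bounded, with $\sigma=\re\lambda>0$. On each harmonic $e^{ikx}$ with $|k|\neq1$, the operator $(\lambda-L)^{-1}$ is polynomially bounded. For $k=1$ and $\lambda=-ic$, the functions $\varphi$ and $\varphi^+$ are polynomially bounded, and
\begin{align}
	(\lambda-L)^{-1}\big(e^{ix}S\big)=-\frac{\ell_c(S)}{W(c)}\,\Delta\big(e^{ix}\tilde\varphi(\cdot,c)\big)+e^{ix}R_cS, \label{eqn:rankone}
\end{align}
where $R_c$ is polynomially bounded.
\end{lemma}

\begin{proof}
On the harmonic $k=0$ we have $L=0$. For $k\neq0$, put $\lambda=-ikc$ and $V=U''/(U-c)$. The resolvent equation is
\begin{align}
	\psi''-k^2\psi-V\psi=\frac{S}{ik(U-c)},\qquad\psi(\pm h)=0. \label{eqn:inhom}
\end{align}

Let $|k|\geq2$. Suppose that $\psi(\pm h)=0$ and $\int|\psi'|^2+k^2|\psi|^2=1$. Then $|\psi|^2\leq\frac14$, and $\psi-\psi(0)$ is $O(\gamma^{1/2})$ in $C^{1/2}([-2,2])$ as a function of $\xi$. By Proposition \ref{prop:inverse} and the Plemelj--Privalov bound for Cauchy integrals of H\"older functions,
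\begin{align*}
	\int V|\psi|^2dy=\frac1\pi\int\frac{g\,q_\gamma\rho\,|\psi|^2}{\xi-c/\gamma}\,d\xi=\kappa_1|\psi(0)|^2\big(W_0(c/\gamma)-1\big)+o(1)
\end{align*}
as $\gamma\to0$, uniformly in $\psi$, $k$ and nonreal $c$. Since $\re W_0\geq-\frac25$ and $\frac14\cdot\frac75\,\kappa_1<0.92$, we conclude that, for small $\gamma$ and all $\psi\in H^1_0$,
\begin{align*}
	\re\int|\psi'|^2+(k^2+V)|\psi|^2\geq\frac1{20}\int|\psi'|^2+k^2|\psi|^2.
\end{align*}
This excludes eigenvalues off the imaginary axis, and gives $\|\psi\|_{H^1}\leq C\sigma^{-1}\|S\|$ in (\ref{eqn:inhom}). Higher derivatives are estimated from the equation.

For $k=\pm1$ there are no eigenvalues off the imaginary axis, because $W$ has no nonreal zeros. Let $k=1$. Since $\int|V|\,dy\leq C(1+|\log\sigma|)$, Gronwall's inequality and the equation show that $\varphi$ and $\varphi^+$ are polynomially bounded. So is the map $S\mapsto\psi_S$, with a gain of two derivatives, where $\psi_S$ solves the differential equation in (\ref{eqn:inhom}) with zero Cauchy data at $y=-h$. Green's identity gives $\psi_S(h)=\ell_c(S)$. The solution of (\ref{eqn:inhom}) is therefore
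\begin{align*}
	\psi=-\frac{\ell_c(S)}{W(c)}\,\tilde\varphi+\big(\psi_S-\ell_c(S)\vartheta\big),
\end{align*}
which proves (\ref{eqn:rankone}).
\end{proof}


\section{The cascade of growth rates}
\label{sec:cascade}
For the flow just constructed, write (\ref{eqn:channel}) as $\partial_tw=Lw+Q(w,w)$, where $Q$ is symmetric and bilinear. Define the residual $\cE(w)=Lw+Q(w,w)-\partial_tw$, and set
\begin{align*}
	b=\alpha/8,\qquad d(t)=e^{-\sqrt{b|t|}}.
\end{align*}
Our goal is the following approximate solution.

\begin{prop} \label{prop:app}
Let $\gamma$ be sufficiently small. For every $M$ there is a real smooth function $w_\app$ of zero mean, defined for $t\leq0$, such that
\begin{align*}
	\|w_\app(t)\|_{H^m}\leq C_m\,d(t)\ \text{ for all }m,\qquad\|\cE(w_\app)(t)\|\leq C\,d(t)^{M+1},
\end{align*}
and $\|\curl^{-1}w_\app(t_n)\|\geq d(t_n)^{5/2}$ along a sequence $t_n\to-\infty$.
\end{prop}

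We invert $\partial_t-L$ on growing exponentials by setting $\cS(e^{\lambda t}S)=e^{\lambda t}(\lambda-L)^{-1}S$. Since $U$ is odd, $L$, $Q$ and $\cS$ commute with the reflection $(x,y)\mapsto(-x,-y)$, as well as with complex conjugation. For $\sigma>0$ and $A\in\mathbb{C}$, let $w[\sigma,A]$ be the sum of the term
\begin{align*}
	\frac{A}{\sinh1}\,\Delta\Big(e^{\sigma t+i(x-\gamma t)}\,\tilde\varphi(y,\gamma+i\sigma)\Big),
\end{align*}
its conjugate, and the reflections of these two. It consists of two real waves, with speeds $\pm\gamma$.

The cubic expression $\cC(w)=2Q(w,\cS Q(w,w))$, evaluated at $w[\sigma,A]$, is a sum of terms proportional to $e^{3\sigma t+i(kx-j\gamma t)}$, with $j,k\in\{\pm1,\pm3\}$. We call a term \emph{resonant} if $|j|=|k|=1$. By Lemma \ref{lem:stable}, $\cS$ is polynomially bounded on the other terms. The four resonant terms are obtained by conjugation and reflection from one of them, which we write as
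\begin{align*}
	|A|^2A\,e^{3\sigma t+i(x-\gamma t)}S_\sigma(y).
\end{align*}
Its effect is measured by the coefficient $G(\sigma)=\ell_{\gamma+3i\sigma}(S_\sigma)$. The next lemma is our reason for using two waves: in the thin-layer limit the contribution of a single wave vanishes.

\begin{lemma} \label{lem:G}
If $\gamma$ is sufficiently small, then $|G(\sigma)|$ is bounded above and below by positive constants as $\sigma\to0$.
\end{lemma}

\begin{proof}
Replace $\tilde\varphi$ by $\varphi$ in the first-order stream functions and vorticities. This changes $G$ by $O(\sigma^{-N}|W(\gamma+i\sigma)|)$, which tends to zero with $\sigma$. All the vorticities are now supported in the layer $\xi\in J$. It suffices to show that the modified $\gamma^4G$ has a nonzero limit as $\gamma$ and $\varepsilon=\sigma/\gamma$ tend to zero.

Take $A=\gamma^2$, and write $\psi=\gamma^2\Psi$, $w=\gamma f$ and $\tau=\gamma t$. Then (\ref{eqn:channel}) becomes
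\begin{align}
	f_\tau+\xi f_x-P_\gamma\Psi_x+\rho^{-1}\Psi_xf_\xi-\gamma\Psi_yf_x=0. \label{eqn:layer}
\end{align}
On the harmonic $k\neq0$ we have $\Psi=-\int G_k(y,y')f\rho\,d\xi'$, where $G_k$ is the Dirichlet Green function of $k^2-\partial_y^2$. If $f$ converges in $C^\infty(J)$, then $\Psi$ converges in $C^\infty(J)$ to the constant $-\kappa_k^{-1}\int f\,d\xi$, and $\Psi_y$ remains bounded there. The last statement also holds for $k=0$. The final term in (\ref{eqn:layer}) therefore disappears in the limit.

Let $\cF$ be the space of smooth functions that are supported in $J$ and vanish to infinite order at $\pm1$. We have $P_\gamma\to P:=\kappa_1g/\pi$ in $\cF$. Differentiation is continuous on $\cF$. So is division by $\xi-\zeta$, jointly in $\zeta$, when $\re\zeta\in\{0,\pm1\}$, even as $\im\zeta\to0$. We use these facts to pass to the limit one order at a time.

At first order, $\varphi$ solves
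\begin{align*}
	\varphi(y)=\sinh(y+h)+\int_{-h}^y\sinh(y-y')V\varphi\,dy'.
\end{align*}
The density of $V\,dy$ with respect to $d\xi$ is bounded in $\cF$, and the layer has width $O(\gamma)$. Hence $\varphi\to\sinh1$ in $C^\infty(J)$, with $\varphi_y$ bounded there, and the same holds for $\varphi^+$. Label the waves $e^{i(x\mp\tau)}$ by $\pm$. Their limits are
\begin{align*}
	\Psi_\pm=1,\qquad f_\pm=\frac{P}{\xi\mp1}.
\end{align*}

At second order we have $k=0$ or $k=\pm2$. For $k=0$ and time frequency $\pm2$, we simply divide the source by a number tending to $\mp2i$. For $k=0$ and time frequency zero, the division by $2\varepsilon$ cancels. Indeed, the $x$-average of $\Psi_xf$ for a real wave has coefficient $2\im(\bar\Psi_\pm f_\pm)$, so the wave contributes exactly
\begin{align*}
	-\frac1\rho\,\partial_\xi\frac{P_\gamma|\Psi_\pm|^2}{|\xi\mp1-i\varepsilon|^2}.
\end{align*}
For $k=2$ the wave speed $\zeta$ tends to $0$ or $\pm1$. The limiting equations are
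\begin{align}
	(\xi-\zeta)f=P\Psi-\frac12\sum\Psi'\partial_\xi f'',\qquad\kappa_2\Psi=-\int f\,d\xi, \label{eqn:second}
\end{align}
where the sum is over ordered pairs of first-order waves with the appropriate total frequency. Eliminating $f$ leaves a scalar equation for $\Psi$, with coefficient $\kappa_2-\kappa_1+\kappa_1W_0(\zeta)>0$. Before the limit, the same elimination gives an integral equation for $\Psi$ on $C^0(J)$, whose operator converges in norm. Thus all the second-order vorticities converge in $\cF$.

It follows that $\gamma^4G\to-G_0\sinh1$, where
\begin{align}
	G_0=\sum k'\Psi'\int\frac{\partial_\xi f''}{\xi-1}\,d\xi=\sum k'\Psi'\int\frac{f''}{(\xi-1)^2}\,d\xi. \label{eqn:G0}
\end{align}
Here the sum is over ordered pairs, consisting of a first-order and a second-order term, whose product is proportional to $e^{i(x-\tau)}$, and $k'$ is the wave number of $\Psi'$.

After integration by parts, every term of (\ref{eqn:G0}) is a combination of integrals $\int PR\,d\xi$, where $R$ is rational and $O(\xi^{-2})$ at infinity. The poles of $R$ lie at $\pm1$, apart from a possible simple pole at $0$. Now $\int P\,(\xi-\zeta)^{-1}d\xi=\kappa_1(W_0(\zeta)-1)$, the function $W_0$ vanishes to infinite order at $\pm1$, and the residues of $R$ sum to zero. Partial fractions therefore give
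\begin{align}
	\int PR\,d\xi=\kappa_1W_0(0)\operatorname{Res}_{\xi=0}R. \label{eqn:residue}
\end{align}
A pole at $0$ arises only from the second-order term with $k=2$ and $\zeta=0$. Denote this term by $(\Psi_*,f_*)$. By (\ref{eqn:second}),
\begin{align*}
	f_*=\frac{P\Psi_*}{\xi}-\frac1\xi\,\partial_\xi\frac{\xi P}{\xi^2-1}.
\end{align*}
Applying (\ref{eqn:residue}) to $\kappa_2\Psi_*=-\int f_*$, we find
\begin{align*}
	\Psi_*=-\frac{\kappa_1W_0(0)}{\kappa_2-\kappa_1+\kappa_1W_0(0)}.
\end{align*}
In (\ref{eqn:G0}), $f_*$ is paired with the conjugate of the wave $-$, for which $k'=-1$. Using (\ref{eqn:residue}) once more,
\begin{align*}
	G_0=-\int\frac{f_*\,d\xi}{(\xi-1)^2}=-\kappa_1W_0(0)(1+\Psi_*)=-\frac{\kappa_1W_0(0)(\kappa_2-\kappa_1)}{\kappa_2-\kappa_1+\kappa_1W_0(0)}\neq0.
\end{align*}
\end{proof}

We now fix $\gamma$. Choose $\sigma_0$ so that the bounds of Lemma \ref{lem:G} hold for $\sigma\leq\sigma_0$, and let $\sigma_n=3^{-n}\sigma_0$. Starting from $A_0=1$, define $A_{n+1}$ by
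\begin{align}
	A_n=-\frac{G(\sigma_{n+1})\sinh1}{W(\gamma+i\sigma_n)}\,|A_{n+1}|^2A_{n+1}. \label{eqn:recursion}
\end{align}
This is possible because $A\mapsto|A|^2A$ is a bijection of $\mathbb{C}$. By (\ref{eqn:Wbound}),
\begin{align*}
	3\log|A_{n+1}|=\log|A_n|-\alpha/\sigma_n+O(\sigma_n^{-1/2}).
\end{align*}
Since $9b=b+\alpha$, it follows that
\begin{align}
	|A_n|=\exp\big(-b/\sigma_n+O(\sigma_n^{-1/2})\big). \label{eqn:An}
\end{align}

To organize the corrections, consider countable series $\sum_\beta e^{\lambda_\beta t+ik_\beta x}f_\beta(y)$ whose terms have zero mean, with $\lambda_\beta$ and $k_\beta$ bounded and $\re\lambda_\beta>0$. We say that such a series belongs to $\cW_r$ if
\begin{align*}
	\sum_\beta\|f_\beta\|_{H^m}\exp\big(s^2b/\re\lambda_\beta\big)<\infty\qquad\text{for all }m\text{ and all }0<s<r.
\end{align*}
The superscripts $o$ and $e$ indicate that all the $k_\beta$ are odd, respectively even.

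\begin{lemma} \label{lem:classes}
These classes have the following properties.
\begin{enumerate}
	\item[(i)] If $w\in\cW_r$ and $s<r$, then $\|w(t)\|_{H^m}\leq C_{m,s}\,d(t)^{2s}$ for $t\leq0$.
	\item[(ii)] $Q$ maps $\cW_r\times\cW_{r'}$ to $\cW_{r+r'}$, and parities add.
	\item[(iii)] $\cS$ maps $\cW^e_r$ to $\cW^e_r$, and $\cW^o_{\sqrt{r^2+8}}$ to $\cW^o_r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two statements follow from the inequalities
\begin{align*}
	\sigma|t|+\frac{s^2b}{\sigma}\geq2s\sqrt{b|t|},\qquad\frac{(s+s')^2}{\sigma+\sigma'}\leq\frac{s^2}{\sigma}+\frac{s'^2}{\sigma'}.
\end{align*}
The third follows from Lemma \ref{lem:stable} and (\ref{eqn:Wbound}), because $\alpha=8b$. The strict inequality $s<r$ in the definition absorbs factors of size $e^{C/\sqrt\sigma}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:app}]
Put
\begin{align*}
	w_1=\sum_{n\geq0}w[\sigma_n,A_n]\in\cW_1^o,\qquad w_2=\cS Q(w_1,w_1)\in\cW_2^e.
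\end{align*}
Then $2Q(w_1,w_2)=\sum_n\cC(w[\sigma_n,A_n])+\cE_1$, where $\cE_1$ comes from the triples $\sigma_i,\sigma_j,\sigma_l$ that are not all equal. Such a triple satisfies
\begin{align*}
	(\sigma_i+\sigma_j+\sigma_l)(\sigma_i^{-1}+\sigma_j^{-1}+\sigma_l^{-1})\geq35/3.
\end{align*}
By (\ref{eqn:An}), we therefore have $\cE_1\in\cW^o_{\sqrt{35/3}}$. Next let
\begin{align*}
	w_3=\cS\sum_{n\geq0}\cC(w[\sigma_n,A_n])-w_1.
\end{align*}
By (\ref{eqn:rankone}) and (\ref{eqn:recursion}), the singular part of $\cS\cC(w[\sigma_{n+1},A_{n+1}])$ is exactly $w[\sigma_n,A_n]$. What remains of it is $|A_{n+1}|^3$ times a polynomially bounded function with growth rate $3\sigma_{n+1}$. The summand $n=0$ has only finitely many terms. Hence $w_3\in\cW_3^o$.

The residual of $w=w_1+w_2+w_3$ is
\begin{align*}
	\cE(w)=\cE_1+2Q(w_2,w_3)+2Q(w_1,w_3)+Q(w_2,w_2)+Q(w_3,w_3).
\end{align*}
Thus, with $r=r_0:=\sqrt{11/3}$, we have
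\begin{align}
	w\in\cW_1^o+\cW_2^e,\qquad\cE(w)\in\cW^o_{\sqrt{r^2+8}}+\cW^e_{r+1}. \label{eqn:induction}
\end{align}

Suppose that (\ref{eqn:induction}) holds for some $r\geq r_0$. Apply $\cS$ to the odd part of the residual, and add the result to $w$. This correction lies in $\cW_r^o$, and the new residual lies in $\cW^o_{r+2}+\cW^e_{r+1}$. Now do the same with the even part. This correction lies in $\cW^e_{r+1}$, and the residual is then in $\cW^o_{r+2}+\cW^e_{r+3}$. So (\ref{eqn:induction}) holds with $r^2$ replaced by
\begin{align*}
	(r+2)^2-8=r^2+4(r-1)\geq r^2+3.
\end{align*}
After finitely many steps we obtain a real $w_\app$ with $w_\app-w_1\in\cW_{r_0}$ and $\cE(w_\app)\in\cW_{M+1}$. The upper bounds follow from Lemma \ref{lem:classes}(i).

For the lower bound, let $t$ be within $2\pi/\gamma$ of $-b/\sigma_n^2$, with $n$ large. Then $d(t)$ is comparable to $e^{-b/\sigma_n}$. By (\ref{eqn:An}), the $j$th summand of $w_1$ has size at most
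\begin{align*}
	\exp\big(-(3^{j-n}+3^{n-j})b/\sigma_n+C\sigma_j^{-1/2}\big).
\end{align*}
The summands with $j\neq n$ therefore add up to $O(d(t)^3)$. The same bound holds for $w_\app-w_1$, since $2r_0>3$. After division by $e^{\sigma_nt}$, the four terms of $w[\sigma_n,A_n]$ are orthogonal over a time period $2\pi/\gamma$. The velocity of the first has norm at least $|A_n|/C$, because $\tilde\varphi=\sinh(y+h)$ near the lower wall. So at some such time $t_n$ the velocity of $w[\sigma_n,A_n]$ has norm at least $d(t_n)^2e^{-C/\sqrt{\sigma_n}}$. For large $n$ this gives the claim.
\end{proof}


\section{Proof of the main theorems}
We first prove Theorem \ref{thm:upper}. Part (a) follows from Propositions \ref{prop:abstract} and \ref{prop:B}.

For part (b), let $n(t)=\sup_{[0,t]}\|w\|$, where $w$ solves (\ref{eqn:pert}). In Lemma \ref{lem:duhamel} we have $f=0$ and $\mu\leq Cn$. Together with part (a), the lemma gives
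\begin{align*}
	n(t)\leq C_1e^{C_1\sqrt t}\big(\epsilon+n(t)^{25/24}\big)
\end{align*}
for some $C_1\geq1$. If $C$ is large, $\epsilon\leq C^{-1}$ and $t\leq C^{-1}\log^2(1/\epsilon)$, then $C_1e^{C_1\sqrt t}\leq\epsilon^{-1/50}$. As long as $n(t)\leq3\epsilon^{49/50}$ we have $n(t)^{25/24}\leq\epsilon$, and hence
\begin{align*}
	n(t)\leq2C_1\epsilon e^{C_1\sqrt t}\leq2\epsilon^{49/50}.
\end{align*}
By continuity this holds on the whole interval, which proves Theorem \ref{thm:upper}.

For Theorem \ref{thm:lower} we use the flow of Proposition \ref{prop:inverse}, with $\gamma$ small. Its spectrum is purely imaginary by Lemma \ref{lem:stable}.

To prove part (a), choose a nonzero smooth function $\chi\geq0$ supported in $(\alpha/2,\alpha)$, and put
\begin{align*}
	Z(c)=\int\chi(r)\,e^{ir/(c-\gamma)}\,dr.
\end{align*}
This function is holomorphic for $c\neq\gamma$ and bounded in the lower half-plane. On the real axis it is smooth, because the Fourier transform of $\chi$ decays rapidly. It is unbounded in the upper half-plane, but $WZ$ is bounded there. Let $\Gamma$ be the boundary of the half-disc $\{|c-\gamma|<1,\ \im c>0\}$, and for $\eta>0$ define
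\begin{align*}
	\psi_\eta(t,y)=\oint_\Gamma e^{-i(c+i\eta)t}\varphi(y,c+i\eta)Z(c)\,dc.
\end{align*}
Each $e^{ix}\psi_\eta$ satisfies the linearization of (\ref{eqn:channel}), and vanishes at $y=-h$.

Any given $y$-derivative of $\varphi$ is polynomially bounded, so a sufficiently high primitive of it in $c$ is continuous up to the real axis. Integrating by parts along $\Gamma$, we see that $\psi_\eta$ converges in $C^\infty$, locally in $t$, as $\eta\to0$. The limit $\psi$ also vanishes at the upper wall, since
\begin{align*}
	\psi(t,h)=\oint_\Gamma e^{-ict}W(c)Z(c)\,dc=0
\end{align*}
by Cauchy's theorem. Thus $\Delta(e^{ix}\psi)$ is a smooth solution of $\partial_tw=Lw$.

Near the lower wall we have $\psi=A(t)\sinh(y+h)$, where $A(t)=\oint_\Gamma e^{-ict}Z\,dc$. The integral around the lower half-disc is zero, so we may replace $\Gamma$ by the full circle and compute the residue:
\begin{align*}
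	A(t)=-2\pi e^{-i\gamma t}\int\chi(r)\sum_{n\geq0}\frac{r^{n+1}t^n}{n!\,(n+1)!}\,dr.
\end{align*}
The series equals $\sqrt{r/t}\,I_1(2\sqrt{rt})$, where $I_1$ is the modified Bessel function. Hence $|A(t)|\geq e^{\sqrt{\alpha t}}$ for large $t$. Taking the real part of the solution proves (a).

It remains to prove (b). By Theorem \ref{thm:upper}(a) there is a constant $C_2>1$ such that $\|e^{sL}\|\leq Ce^{(C_2-1)\sqrt{bs}}$ for $s\geq0$. Choose $M\geq3$ so large that
\begin{align*}
	M':=M+\tfrac1{25}\qquad\text{and}\qquad M'':=M+\tfrac1{50}
\end{align*}
satisfy $M'^2\geq M''^2+C_2^2$. Take $w_\app$ from Proposition \ref{prop:app}, and let $w$ be the smooth solution of (\ref{eqn:pert}) with $w(-T)=w_\app(-T)$. The difference $z=w-w_\app$ satisfies
\begin{align*}
	\partial_tz+\bu\cdot\nabla z=Kz+f,\qquad f=\cE(w_\app)-\curl^{-1}z\cdot\nabla w_\app.
\end{align*}

Suppose that $\|z\|\leq d^M$ on $[-T,t]$, where $t\leq0$. On this interval we have $\|f\|\leq Cd^{M+1}$ and $\mu\leq Cd$. The function $I$ of Lemma \ref{lem:duhamel} therefore satisfies $I\leq Cd^{M'}$, with $C$ independent of $T$. The Cauchy--Schwarz inequality gives
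\begin{align*}
	M'\sqrt{|t|+s}\geq M''\sqrt{|t|}+C_2\sqrt s\qquad(s\geq0).
\end{align*}
Hence Lemma \ref{lem:duhamel} yields
\begin{align*}
	\|z(t)\|\leq Cd(t)^{M'}+C\int_0^\infty e^{(C_2-1)\sqrt{bs}}\,d(t-s)^{M'}ds\leq Cd(t)^{M''}.
\end{align*}
There is a time $t_*<0$, independent of $T$, such that the right side is at most $\frac12d(t)^M$ for $t\leq t_*$. By continuity, $\|z\|\leq d^M$ on all of $[-T,t_*]$.

Now fix one of the times $t_n\leq t_*$ of Proposition \ref{prop:app}, with $n$ large. For every $T>|t_n|$ we have
\begin{align*}
	\|\bu(t_n)-\bu_0\|\geq d(t_n)^{5/2}-Cd(t_n)^3\geq\tfrac12d(t_n)^{5/2}=:\delta_0.
\end{align*}
Finally, take $T=4b^{-1}\log^2(1/\epsilon)$. Then $\|w(-T)\|_{H^m}\leq C_m\epsilon^2\leq\epsilon$ when $\epsilon$ is small, and the perturbation reaches the size $\delta_0$ after a time less than $T$. A translation in time completes the proof of Theorem \ref{thm:lower}.


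\end{document}
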